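\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\def\RR{{\mathbb R}}
\def\HH{{\mathcal H}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Def}{Definition}[section]
\newtheorem{thm}[Def]{Theorem}
\newtheorem{lem}[Def]{Lemma}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{cor}[Def]{Corollary}
\newtheorem{question}[Def]{Question}
\theoremstyle{remark}
\newtheorem{rem}[Def]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The $\sigma_k$-Loewner-Nirenberg problem is smoothly solvable up to isotopy exactly on $(n-k)$-handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $2\le k\le n$, we prove that a smooth bounded domain in $\RR^n$ is isotopic to one on which the $\sigma_k$-Loewner-Nirenberg problem has a smooth solution if and only if it can be built from handles of index at most $n-k$. The existence part holds in every Riemannian manifold, with no restriction on $k$ or on the curvature. If a Euclidean domain needs handles of index $h>n-k$, its viscosity solution fails to be differentiable on a set of positive $h$-dimensional Hausdorff measure. For $k=2$ this yields a dichotomy: either an isotopy makes the solution smooth, or the non-differentiability set has dimension $n-1$ throughout the isotopy class.
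\end{abstract}

\section{Introduction}

Throughout, $n\ge3$ and $2\le k\le n$. Let $\sigma_k$ be the $k$-th elementary symmetric polynomial on $\RR^n$, and put
\[
\Gamma_k=\{\sigma_1>0,\ldots,\sigma_k>0\},\qquad f=\Big(\sigma_k\Big/\binom nk\Big)^{1/k}.
\]
We apply this notation to symmetric matrices and tensors through their eigenvalues. For a positive function $w$ on an open subset of a Riemannian manifold $(M^n,g)$ with Schouten tensor $A_g$, let
\[
S_g[w]=-w\nabla^2w+\tfrac12|\nabla w|^2g-w^2A_g .
\]
The eigenvalues of $S_g[w]$ relative to $g$ are those of $-A_{w^{-2}g}$ relative to $w^{-2}g$. We drop the subscript when $g$ is Euclidean. The $\sigma_k$-Loewner-Nirenberg problem on a smooth domain $\Omega\Subset M$ is
\begin{align}
&f(S_g[w])=\tfrac12,\qquad S_g[w]\in\Gamma_k,\qquad w>0\qquad\text{in }\Omega,\label{Eq}\\
&w(x)\to0\quad\text{as } d(x):=\dist(x,M\setminus\Omega)\to0.\label{BC}
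\end{align}
The more customary unknown is $u=w^{-\frac{n-2}2}$, and the case $k=1$ is the problem solved in \cite{LoNi}. In terms of $w$, weak solutions are defined as follows.

\begin{Def}\label{Def:visc}
A positive continuous function $w$ on an open subset of $\RR^n$ is a viscosity solution of \eqref{Eq} if, whenever $\varphi\in C^2$ and $\varphi(x_0)=w(x_0)$,
\begin{enumerate}[(a)]
\item $\varphi\le w$ near $x_0$ implies $S[\varphi](x_0)\in\Gamma_k$ and $f(S[\varphi](x_0))\ge\frac12$;
\item $\varphi\ge w$ near $x_0$ implies $S[\varphi](x_0)\notin\Gamma_k$ or $f(S[\varphi](x_0))\le\frac12$.
\end{enumerate}
\end{Def}

On a smooth bounded domain $\Omega\subset\RR^n$, problem \eqref{Eq}-\eqref{BC} has exactly one viscosity solution $w_\Omega$, and it is locally Lipschitz (Gonz\'alez, Li and Nguyen \cite{GLN}; see also \cite{LNW}). Li and Nguyen \cite{LN} discovered that on an annulus its gradient jumps across a sphere. They raised the problem of finding conditions on $\Omega$ under which the solution is smooth, and asked about the Hausdorff dimension of the singular set.

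The following has been proved since. Li, Nguyen and Xiong \cite{LNX} showed that, for some $\delta>0$,
\begin{equation}\label{Eq:LNX}
w_\Omega/d\in C^\infty(\{0<d<\delta\})\cap C^2(\{0\le d\le\delta\}),\qquad w_\Omega/d=1\ \text{ on }\partial\Omega,
\end{equation}
and that $w_\Omega\notin C^1(\Omega)$ when $\partial\Omega$ is disconnected. Fang and Gursky \cite{FG} observed that admissibility bounds Morse indices, and deduced that a smooth solution forces $H_q(\Omega;\mathbb Z)=0$ for $q>n-k$. In the positive direction, the solution is smooth on small perturbations of a ball by the work of Mazzeo and Pacard \cite{MP}, and on all bounded convex domains by a theorem of Wu and Zhou \cite{WZ}. These domains are topological balls. For $k>n/2$ the singular set is Lebesgue-null \cite{Wu}, and singular sets which are assumed to be hypersurfaces are studied in \cite{DN3}.

In this paper we determine exactly which topological types carry smooth solutions, and we bound the singular set from below for all the other types.

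Two smooth open sets $\Omega,\Omega'\Subset M$ are called \emph{isotopic} if a compactly supported smooth isotopy of $M$ carries one onto the other. We write $h(\Omega)$ for the least integer $h$ such that $\bar\Omega$ has a handle decomposition with all indices at most $h$. Equivalently, $\bar\Omega$ carries a Morse function with indices at most $h$ which has $\partial\Omega$ as its top level and no critical point there. For a domain with non-empty boundary, $0\le h(\Omega)\le n-1$.

\begin{thm}\label{Thm:Main}
Suppose that $n\ge3$, $2\le k\le n$, and $\Omega\subset\RR^n$ is a smooth bounded domain. The following are equivalent.
\begin{enumerate}[(i)]
\item $\Omega$ is isotopic to a domain $\Omega'$ with $w_{\Omega'}\in C^\infty(\Omega')$.
\item $\Omega$ is isotopic to a domain $\Omega'$ such that $w_{\Omega'}$ is differentiable outside a set of $\HH^{n-k+1}$-measure zero.
\item $h(\Omega)\le n-k$.
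\end{enumerate}
\end{thm}

For example, every compact polyhedron of dimension at most $n-k$ in $\RR^n$ has a regular neighborhood with a smooth solution. When $n=3$ and $k=2$, condition (iii) says that $\bar\Omega$ is a handlebody in the classical sense, knotted or not. When $k=n$, it says that $\bar\Omega$ is diffeomorphic to a ball. When $n\ge6$ and both $\Omega$ and $\partial\Omega$ are connected and simply connected, Smale's theory of minimal handle decompositions \cite{Sm} turns it into $H^q(\Omega;\mathbb Z)=0$ for $q>n-k$.

Theorem \ref{Thm:Main} is a counterpart of the topological characterizations of mean convex and $p$-convex domains \cite{LM,Sha} and of Stein domains \cite{El}. In those results one constructs an object satisfying an open inequality. Here the domain determines the solution, and we have to control a degenerate elliptic equation which has no a priori $C^2$ estimate.

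The implication (iii)$\Rightarrow$(i) is a special case of our next result.

\begin{thm}\label{Thm:Exist}
Suppose that $n\ge3$, $2\le k\le n$, $(M^n,g)$ is a Riemannian manifold, and $\Omega\Subset M$ is a smooth domain with $h(\Omega)\le n-k$. Then $\Omega$ is isotopic to a domain $\Omega'\Subset\Omega$ on which \eqref{Eq}-\eqref{BC} has a solution $w\in C^\infty(\Omega')$. Moreover, $w/d\to1$ and $|\nabla w-\nabla d|\to0$ at $\partial\Omega'$.
\end{thm}

For comparison, the general existence theorems of Duncan and Nguyen \cite{DN1,DN2} on manifolds with boundary give Lipschitz solutions for $k\le n/2$, without changing the domain.

\begin{rem}
Theorem \ref{Thm:Exist} is a converse to the obstruction of \cite{FG} in the setting of that paper, where $A_g\in\bar\Gamma_k$. Indeed, the argument of \cite{FG} is that $-w\nabla^2w=S_g[w]+w^2A_g\in\Gamma_k$ at critical points of $w$. A Morse approximation of $-w$ therefore has indices at most $n-k$. So on such backgrounds the hypothesis $h(\Omega)\le n-k$ is also necessary for the conclusion.
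\end{rem}

We turn to the size of the singular set. For a smooth bounded domain $\Omega\subset\RR^n$, let $J(\Omega)$ be the set of points at which $w_\Omega$ is not differentiable.

\begin{thm}\label{Thm:Size}
Suppose that $n\ge3$, $2\le k\le n$, and $\Omega\subset\RR^n$ is a smooth bounded domain with $h:=h(\Omega)>n-k$. Then $\HH^{h}(J(\Omega))>0$.
\end{thm}

In particular, $\HH^q(J(\Omega))>0$ whenever $q>n-k$ and $H_q(\Omega;\mathbb Z)\neq0$. The theorem also covers cases which homology does not detect. The exterior of a non-trivial knot, placed in $\RR^3$ by stereographic projection, has connected boundary and $H_2=0$. It is not a handlebody, so $\HH^2(J)>0$ for $k=2,3$.

\begin{cor}\label{Cor:Dich}
Let $\Omega\subset\RR^n$ be a smooth bounded domain. If $h(\Omega)=n-1$, for instance if $\partial\Omega$ is disconnected, then $J(\Omega)$ has positive and $\sigma$-finite $\HH^{n-1}$-measure for every $2\le k\le n$. Hence, for $k=2$, exactly one of the following holds.
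\begin{enumerate}[(i)]
\item $\Omega$ is isotopic to a domain with a smooth solution.
\item $J(\Omega')$ has Hausdorff dimension $n-1$ for every $\Omega'$ isotopic to $\Omega$.
\end{enumerate}
\end{cor}

The isotopy in Theorem \ref{Thm:Main} cannot be dispensed with, even for topological balls.

\begin{prop}\label{Prop:Neck}
Suppose that $n\ge3$ and $2\le k\le n$. Every smooth bounded domain in $\RR^n$ is isotopic to a domain $\Omega$ with $\HH^{n-1}(J(\Omega))>0$.
\end{prop}

Our results leave the following question open.

\begin{question}
Suppose that $n-k<h(\Omega)<n-1$. Is $\Omega$ isotopic to a domain $\Omega'$ for which $J(\Omega')$ has Hausdorff dimension exactly $h(\Omega)$?
\end{question}

We comment on the proofs. For Theorem \ref{Thm:Exist} we attach the handles one at a time, along slowly bending profiles of the kind introduced by Gromov and Lawson \cite{GL}. Seen from any interior point, at the scale of the distance to the boundary, the new domain is close to the old domain, to a round cylinder, or to a round cone times a Euclidean space. We solve the equation on these models by an ODE analysis. The model solutions stay uniformly elliptic as the cones close up to the cylinder $\RR^j\times B^{n-j}$, provided that $j\le n-k$. They can then be patched together and corrected to an exact solution.

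For Theorem \ref{Thm:Size} we use the index bound of \cite{FG}. It cannot be applied to a mollification of $w_\Omega$, because the term $|\nabla w|^2$ produces an error of the wrong sign wherever the gradient is discontinuous. We show that this error is confined to $J(\Omega)$. If $\HH^j(J(\Omega))=0$, it can be absorbed by a $C^1$-small potential, at the cost of allowing critical points of index up to $j-1$.

The proofs occupy Section \ref{Sec:Proofs}. Subsections \ref{ssec:prelim}--\ref{ssec:exist} lead to Theorem \ref{Thm:Exist}, and Subsections \ref{ssec:lemmas}--\ref{ssec:rest} to the remaining statements. A gradient estimate is deferred to the appendix.

\section{Proofs}\label{Sec:Proofs}

We use some standard properties of $\Gamma_k$ and $f$. The matrices in $\Gamma_k$ form an open convex cone. On it $f$ is concave, elliptic and homogeneous of degree one, with $f(I)=1$, and $f$ vanishes on its boundary. If $\lambda\in\bar\Gamma_k$, the sum of any $n-k+1$ entries of $\lambda$ is non-negative. Note also that $S_g[cw]=c^2S_g[w]$, and that \eqref{Eq} is invariant under $(g,w)\mapsto(c^{-2}g,c^{-1}w)$.

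\subsection{Preliminaries}\label{ssec:prelim}

For an open set $D\subsetneq\RR^n$ we write $d_D=\dist(\cdot,\RR^n\setminus D)$.

\begin{lem}\label{Lem:Balls}
Every viscosity solution $w$ of \eqref{Eq} in $D$ satisfies $w\ge\frac12d_D$. If in addition $D$ is bounded, $w\to0$ at $\partial D$ and $\bar B_1(y)\cap\bar D=\emptyset$, then $w\le\frac12(|x-y|^2-1)$.
\end{lem}

\begin{proof}
The functions $\varphi=\pm(r^2-|x-y|^2)/(2r)$ satisfy $S[\varphi]=\frac12I$. Take the plus sign and $B_r(y)\Subset D$. If $c=\max_{\bar B_r(y)}\varphi/w>1$, then $\varphi/c$ touches $w$ from below while $f(S[\varphi/c])<\frac12$, which is impossible. Hence $w(y)\ge r/2$. For the second claim take the minus sign and $r=1$. If $c=\max w/\varphi>1$, then $c\varphi$ contradicts Definition \ref{Def:visc}(b).
\end{proof}

\begin{Def}
Let $\Omega$ be an open subset of $\RR^n$, or a relatively compact open subset of $(M,g)$, with non-empty complement. A smooth solution of \eqref{Eq} in $\Omega$ is \emph{tame} if, for some constant $C$,
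\begin{equation}\label{Eq:tame}
C^{-1}d\le w\le Cd,\qquad |\nabla w|+w|\nabla^2w|\le C .
\end{equation}
\end{Def}

For a tame solution, $S_g[w]$ is bounded and $f(S_g[w])=\frac12$, so $S_g[w]$ stays in a compact subset of $\Gamma_k$. The Evans-Krylov and Schauder estimates \cite[Chapter 17]{GT}, applied on balls of radius comparable to $d$, then give
\begin{equation}\label{Eq:higher}
w^{l-1}|\nabla^lw|\le C_l\qquad\text{for all }l\ge1 .
\end{equation}

The next lemma is an instance of the Omori-Yau maximum principle.

\begin{lem}\label{Lem:Unique}
An open set $D\subsetneq\RR^n$ carries at most one tame solution.
\end{lem}

\begin{proof}
Let $w_1,w_2$ be tame and put $\chi=\ln\frac{1+|x|^2}{w_2}$. Since $w_2\le C(1+|x|)$, the function $\chi$ is proper and bounded below on $D$, and $w_2|\nabla\chi|+w_2^2|\nabla^2\chi|\le C$. As $w_1/w_2$ is bounded, $e^{-\varepsilon\chi}w_1/w_2$ attains its maximum at some $x_\varepsilon$. There a multiple of $e^{\varepsilon\chi}w_2$ touches $w_1$ from above, so
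\[
S[w_1]\ge (w_1/w_2)^2\big(S[w_2]+O(\varepsilon)\big)\quad\text{at }x_\varepsilon.
\]
Applying $f$ gives $(w_1/w_2)(x_\varepsilon)\le1+C\varepsilon$. Thus $w_1/w_2\le(1+C\varepsilon)e^{\varepsilon(\chi-\inf\chi)}$ in $D$. Letting $\varepsilon\to0$ we get $w_1\le w_2$, and the reverse inequality follows by symmetry.
\end{proof}

\subsection{ODE analysis on cones and cylinders}\label{ssec:ODE}

For $1\le j\le n-k$ put $m=n-j$ and write $x=(y,t,z)\in\RR^{j-1}\times\RR\times\RR^m$. A \emph{model} is a ball, a half-space, or the image under a similarity of one of the sets
\[
\RR^j\times B^m_1,\qquad D_\theta=\{t>|z|\cot\theta\}\quad(0<\theta<\pi/2),
\]
for some $1\le j\le n-k$.

\begin{prop}\label{Prop:Models}
Every model $D$ carries a tame solution $w_D$, and the constant in \eqref{Eq:tame} depends only on $n$ and $k$.
\end{prop}

\begin{proof}
For the unit ball take $\frac12(1-|x|^2)$, and for a half-space take $d_D$. Now fix $1\le j\le n-k$, so that $m\ge k\ge2$.

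\medskip\noindent{\it Step 1: The ODE.}
For $\kappa\in[0,1]$ let $\sn$ solve $\sn''+\kappa\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and let $\cs=\sn'$. We seek $w$ in the form
\[
w=\psi(|z|)\quad\text{if }\kappa=0,\qquad w=\sqrt\kappa\,\varrho\,\psi(\vartheta/\sqrt\kappa)\quad\text{if }\kappa>0,
\]
where $t=\varrho\cos\vartheta$ and $|z|=\varrho\sin\vartheta$, with $\psi(0)=1$ and $\psi'(0)=0$. For $\psi=\psi(r)$ set
\[
s=\tfrac12(\kappa\psi^2+\psi'^2),\qquad \alpha=-\kappa\psi-\frac{\cs}{\sn}\,\psi',\qquad\beta=-\kappa\psi-\psi''.
\]
Then $|\nabla w|^2=2s$. The eigenvalues of $-w\nabla^2w$ are $0$, $\psi\alpha$ and $\psi\beta$, with multiplicities $j$, $m-1$ and $1$. So the eigenvalues of $S[w]$ are $(\lambda',s+\psi\beta)$, where
\[
\lambda'=(\underbrace{s,\ldots,s}_{j},\underbrace{s+\psi\alpha,\ldots,s+\psi\alpha}_{m-1}).
\]
Direct differentiation gives
\begin{equation}\label{Eq:ids}
(\alpha\sn)'=\beta\cs,\qquad s'=-\beta\psi'.
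\end{equation}
Where $\psi>0$ and $\lambda'\in\Gamma_{k-1}$, equation \eqref{Eq} is equivalent to
\begin{equation}\label{Eq:ODE}
s+\psi\beta=\frac{2^{-k}\binom nk-\sigma_k(\lambda')}{\sigma_{k-1}(\lambda')} .
\end{equation}
Admissibility follows from \eqref{Eq:ODE}, since $(\lambda',\mu)\in\Gamma_k$ for large $\mu$ and $\sigma_k(\lambda',\mu)>0$ for all $\mu\ge s+\psi\beta$. For $r>0$, \eqref{Eq:ODE} is a regular second order ODE for $\psi$.

\medskip\noindent{\it Step 2: The solution near the axis.}
Let $e_*\in\RR^n$ have $j$ entries $0$ and $m$ entries $1$. Since $m\ge k$, we have $e_*\in\Gamma_k$. This is the only place where $j\le n-k$ is used. Hence for each $\kappa\in[0,1]$ there is a unique $\alpha_\kappa\ge0$ with
\[
f\big(\tfrac\kappa2(1,\ldots,1)+\alpha_\kappa e_*\big)=\tfrac12 .
\]
The argument of $f$ lies in $\Gamma_k$, $\alpha_\kappa$ is continuous in $\kappa$, and $\alpha_\kappa>0$ for $\kappa<1$.

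We take $\beta(r)=b(r/r_0)$, with $b\in C([0,1])$, as the unknown on $[0,r_0]$. It determines
\[
\psi(r)=\cs(r)-\int_0^r\sn(r-r')\beta(r')\,dr',\qquad \alpha(r)=\frac1{\sn(r)}\int_0^r\beta\cs .
\]
In the variable $\xi=r/r_0$, the expression $\sigma_k(\lambda',s+\psi\beta)-2^{-k}\binom nk$ is a smooth $C([0,1])$-valued function of $(b,r_0,\kappa)$, including at $r_0=0$. It vanishes at $(\alpha_\kappa,0,\kappa)$. Its derivative in $b$ there is a positive multiple of
\[
b\mapsto b+\frac{m-1}\xi\int_0^\xi b,
\]
which has the bounded inverse $q\mapsto q-(m-1)\xi^{-m}\int_0^\xi\eta^{m-1}q(\eta)\,d\eta$. By the implicit function theorem and the compactness of $[0,1]$, there is a small $r_0>0$, independent of $\kappa$, and a solution on $[0,r_0]$ which depends continuously on $\kappa\in[0,1]$. On this interval $\psi$ is close to $1$, and $\alpha,\beta$ are close to $\alpha_\kappa$ and equal to it at $r=0$.

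The corresponding $w$ is a $C^2$ admissible solution near the axis, and is therefore smooth \cite[Lemma 17.16]{GT}. Also $s(r_0)>0$ for every $\kappa\in[0,1]$: for $\kappa>0$ because $\psi>0$, and for $\kappa=0$ because $\psi'=-r\alpha<0$. So $s(r_0)$ is bounded below independently of $\kappa$.

\medskip\noindent{\it Step 3: Continuation.}
Let $\kappa<1$, and let $[0,R)$ be the largest interval on which the solution exists and satisfies
\[
\psi>0,\qquad\alpha>0,\qquad s<\tfrac12 .
\]
The inequality $\alpha>0$ reads $\psi'\cs<-\kappa\psi\sn$. It follows that $\cs>0$ and $\psi'<0$ on $(0,R)$. In particular $\psi\le1$ and $\sqrt\kappa R\le\pi/2$.

On $[r_0,R)$, if this is non-empty, we have $0<\psi\alpha\le\sqrt{2s}/\sin r_0$. At a point of this interval where $\beta\le0$, the equation gives
\[
\tfrac12\le s+\psi\alpha\le s+\sqrt{2s}/\sin r_0,
\]
so that $s\ge s_1(r_0)>0$. At a point where $\beta>0$, we have $s'>0$ by \eqref{Eq:ids}. Therefore $s\ge\min(s(r_0),s_1)$. The entries of $\lambda'$ thus lie between two positive constants, and \eqref{Eq:ODE} bounds $\psi\beta$. Together with Step 2, this gives
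\begin{equation}\label{Eq:C2}
|\psi\alpha|+|\psi\beta|\le C(n,k)\quad\text{on }[0,R).
\end{equation}
The lower bound on $s$ also shows that $R<\infty$ when $\kappa=0$.

We claim that $\psi(R^-)=0$. If not, the solution extends past $R$ by the bounds above. Since $\alpha(R)\ge0$ and $\psi(R)>0$, we have $\cs(R)>0$. At $r=R$ one of three cases occurs.
\begin{itemize}
\item $\alpha=0$ and $s<\frac12$. Then $(\alpha\sn)'\le0$, so $\beta\le0$ and $f(S[w])\le s<\frac12$.
\item $\alpha>0$ and $s=\frac12$. Then $\psi'<0$ and $s'\ge0$, so $\beta\ge0$ and $f(S[w])>\frac12$.
\item $\alpha=0$ and $s=\frac12$. Then $\kappa>0$, and $\psi$ has the same Cauchy data at $R$ as $\kappa^{-1/2}\cs$. The latter solves \eqref{Eq:ODE} with $\alpha\equiv0$. By uniqueness, $\alpha=0$ on an interval to the left of $R$.
\end{itemize}
Each case is contradictory, which proves the claim.

So $w$ is a smooth solution vanishing on the boundary of $D$, where $D=\RR^j\times B_R^m$ if $\kappa=0$, and $D=D_\theta$ with $\theta=\theta(\kappa)=\sqrt\kappa R\in(0,\pi/2]$ if $\kappa>0$. Since $|\nabla w|\le1$, we have $w\le d_D$. With Lemma \ref{Lem:Balls} and \eqref{Eq:C2}, this gives \eqref{Eq:tame} with a uniform constant.

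\medskip\noindent{\it Step 4: Every angle occurs.}
For $\kappa\in(0,1)$ the bounds $\frac12d_D\le w\le d_D$ read
\begin{equation}\label{Eq:angle}
\tfrac12\sn(R-r)\le\psi(r)\le\sn(R-r).
\end{equation}
At $r=0$ we obtain $\sqrt\kappa\le\sin\theta(\kappa)\le2\sqrt\kappa$. So $\theta(\kappa)$ tends to $0$ as $\kappa\to0$ and to $\pi/2$ as $\kappa\to1$.

Let $\kappa_i\to\kappa\in(0,1)$ and $r<R(\kappa)$. By continuous dependence, $R(\kappa_i)>r$ for large $i$ and $\psi_{\kappa_i}(r)\to\psi_\kappa(r)$. Taking $r$ close to $R(\kappa)$ and using the first inequality in \eqref{Eq:angle}, we see that $R(\kappa_i)\to R(\kappa)$. Thus $\theta(\kappa)$ is continuous, and it takes every value in $(0,\pi/2)$.
\end{proof}

\begin{lem}\label{Lem:Conv}
Let $D$ be a model. Let $g_i$ and $\delta_i$ be metrics and continuous functions, defined on balls exhausting $\RR^n$, such that $g_i$ converges to the Euclidean metric in $C^\infty_{\rm loc}$ and $\delta_i\to d_D$ in $C^0_{\rm loc}$. Suppose that $w_i$ is a smooth solution of \eqref{Eq} for $g_i$ in $\{\delta_i>0\}$, and that it satisfies \eqref{Eq:tame} with $\delta_i$ in place of $d$ and with $C$ independent of $i$. Then $w_i\to w_D$ in $C^\infty_{\rm loc}(D)$.
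\end{lem}

\begin{proof}
By the interior estimates which gave \eqref{Eq:higher}, every subsequence has a further subsequence converging smoothly to a tame solution in $D$. That solution is $w_D$ by Lemma \ref{Lem:Unique}.
\end{proof}

A smooth domain blows up to a half-space along any sequence of points approaching its boundary. So Lemma \ref{Lem:Conv} shows that a tame solution on a smooth $\Omega\Subset M$ satisfies
\begin{equation}\label{Eq:bdry}
w/d\to1\quad\text{and}\quad|\nabla w-\nabla d|\to0\qquad\text{at }\partial\Omega .
\end{equation}

\subsection{A gluing proposition}\label{ssec:glue}

Let $(M,g)$ be closed, let $\Omega_0,\Omega_1,\ldots\subsetneq M$ be open, and put $d_i=\dist(\cdot,M\setminus\Omega_i)$. For $x\in\Omega_i$ we identify $T_xM$ isometrically with $\RR^n$ and set
\[
\Phi_{i,x}(\xi)=\exp_x\big(d_i(x)\xi\big),\qquad d_{i,x}=\frac{d_i\circ\Phi_{i,x}}{d_i(x)} .
\]
Note that $d_{i,x}(0)=1$ and $0\le d_{i,x}(\xi)\le1+|\xi|$.

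\begin{prop}\label{Prop:Glue}
Suppose that $\Omega_0$ is empty or carries a tame solution $w_0$, and that
\begin{enumerate}[(H1)]
\item $d_i\to d_0$ uniformly on $M$;
\item whenever $i\to\infty$ along a subsequence, $x_i\in\Omega_i$ and $d_i(x_i)\to0$, a further subsequence of $d_{i,x_i}$ converges locally uniformly to $d_D$ for some model $D$.
\end{enumerate}
Then $\Omega_i$ carries a tame solution for all large $i$.
\end{prop}

\begin{proof}
Fix $c\in(0,\frac1{10})$ so small that $10c\operatorname{diam}M$ is less than the injectivity radius, and let $B_{i,x}=B(x,c\,d_i(x))$. Choose $\tau_i\to0$, $\tau_i>0$, with $\sup|d_i-d_0|=o(\tau_i)$.

\medskip\noindent{\it Step 1: Local approximate solutions.}
For large $i$ and $x\in\Omega_i$ we define a function $w_{i,x}$ on $B_{i,x}$. If $d_i(x)\ge\tau_i$, let $w_{i,x}=w_0$. For the points with $d_i(x)<\tau_i$, hypothesis (H2) allows us to choose models $D_{i,x}$ such that
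\[
\sup_{\{x\,:\,0<d_i(x)<\tau_i\}}\ \sup_{\xi\in\RR^n}\frac{|d_{i,x}(\xi)-d_{D_{i,x}}(\xi)|}{(1+|\xi|)^2}\to0\quad\text{as }i\to\infty.
\]
For these points we let $w_{i,x}=d_i(x)\,w_{D_{i,x}}\circ\Phi_{i,x}^{-1}$.

Take a Whitney partition of unity $\{\chi_a\}$ on $\Omega_i$. Thus $\chi_a$ is supported in $B_{i,x_a}$, each $B_{i,x}$ meets at most $N$ of the balls $B_{i,x_a}$, and $d_i^l|\nabla^l\chi_a|\le C_l$, with $N$ and $C_l$ independent of $i$. Define
\[
\bar w_i=\sum_a\chi_a\,w_{i,x_a}.
\]

\medskip\noindent{\it Step 2: Estimates for $\bar w_i$.}
Consider any sequence $x_i\in\Omega_i$ and put $\ell_i=d_i(x_i)$. If $\ell_i$ is bounded away from zero, then for large $i$ we have $\bar w_i=w_0$ on $B_{i,x_i}$, and $d_0/d_i\to1$ there.

Suppose instead that $\ell_i\to0$, and pass to a subsequence with $d_{i,x_i}\to d_D$. Let $x_i'$ be one of the centers $x_a$ whose ball meets $B_{i,x_i}$, so that $d_i(x_i')/\ell_i\in[\frac12,2]$. We claim that
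\begin{equation}\label{Eq:overlap}
\ell_i^{-1}\,w_{i,x_i'}\circ\Phi_{i,x_i}\to w_D\quad\text{smoothly.}
\end{equation}
It suffices to consider two cases, and in both Lemma \ref{Lem:Conv} applies.
\begin{itemize}
\item If $d_i(x_i')\ge\tau_i$, then $\sup|d_i-d_0|=o(\ell_i)$. So the rescalings of $d_0$ also converge to $d_D$, and we apply the lemma to the rescalings of $w_0$.
\item If $d_i(x_i')<\tau_i$, the maps $\Phi_{i,x_i'}^{-1}\circ\Phi_{i,x_i}$ subconverge in $C^\infty_{\rm loc}$ to a similarity. We pull back $w_{D_{i,x_i'}}$, $d_{D_{i,x_i'}}$ and the Euclidean metric by these maps, and rescale by $d_i(x_i')/\ell_i$. The distance functions converge to $d_D$ by the choice of $D_{i,x_i'}$, and the constants in \eqref{Eq:tame} are uniform by Proposition \ref{Prop:Models}.
\end{itemize}
Since $\sum_a\chi_a=1$, it follows from \eqref{Eq:overlap} that $\ell_i^{-1}\bar w_i\circ\Phi_{i,x_i}\to w_D$ in $C^\infty(B_c(0))$.

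The function $w_0$ and all the $w_D$ obey \eqref{Eq:tame} and \eqref{Eq:higher} with uniform constants, and the sequence $x_i$ was arbitrary. Hence there are a constant $C$ and a compact set $\mathcal K\subset\Gamma_k$ such that, for large $i$,
\begin{equation}\label{Eq:approx}
C^{-1}d_i\le\bar w_i\le Cd_i,\qquad d_i^{\,l-1}|\nabla^l\bar w_i|\le C\ \ (1\le l\le4),\qquad S_g[\bar w_i]\in\mathcal K
\end{equation}
in $\Omega_i$. For the same reason, $E_i=f(S_g[\bar w_i])-\frac12$ satisfies
\[
\sup_{\Omega_i}\big(|E_i|+d_i|\nabla E_i|\big)\to0 .
\]

\medskip\noindent{\it Step 3: Correction.}
Let $\bar g=\bar w_i^{-2}g$. The function $e^{-v}\bar w_i$ solves \eqref{Eq} if $v$ is small in $C^2$ with respect to $\bar g$ and
\[
\mathcal N(v):=f\big(-A_{\bar g}+\bar\nabla^2v-dv\otimes dv+\tfrac12|dv|_{\bar g}^2\,\bar g\big)-\tfrac12e^{2v}=0,
\]
where eigenvalues are now taken relative to $\bar g$. Let $X^l$ be the space of functions on $\Omega_i$ for which the norm $\sup_x\|v\circ\Phi_{i,x}\|_{C^{l,1/2}(B_c(0))}$ is finite. By \eqref{Eq:approx}, $\mathcal N$ is a $C^2$ map from a fixed neighborhood of $0$ in $X^2$ to $X^0$, with bounds independent of $i$. Moreover, $\mathcal N(0)=E_i\to0$ in $X^0$, and
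\[
L:=\mathcal N'(0)=F^{ab}\bar\nabla_{ab}-1
\]
is uniformly elliptic in the charts $\Phi_{i,x}$, again with bounds independent of $i$.

Given $q\in X^0$, solve $Lv=q$ with zero boundary values on smooth sets exhausting $\Omega_i$. The maximum principle gives $|v|\le\sup|q|$. The interior Schauder estimates then give a limit $v\in X^2$ with $Lv=q$ and $\|v\|_{X^2}\le C\|q\|_{X^0}$.

The operator $L$ is also injective. Indeed, $\chi=-\ln\bar w_i$ is proper, bounded below, and has bounded $\bar g$-Hessian. If $v\in X^2$ and $Lv=0$, then $v\le C\varepsilon$ at a maximum point of $v-\varepsilon\chi$. Letting $\varepsilon\to0$ gives $v\le0$, and likewise $v\ge0$.

So $L$ is invertible with a uniform bound. For large $i$ the contraction principle provides $v_i$ with $\mathcal N(v_i)=0$ and $\|v_i\|_{X^2}\le C\|E_i\|_{X^0}$. The function $e^{-v_i}\bar w_i$ is smooth by elliptic regularity, and it is a tame solution by \eqref{Eq:approx}.
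\end{proof}

\subsection{Proof of Theorem \ref{Thm:Exist}}\label{ssec:exist}

\begin{prop}\label{Prop:Handle}
Let $\Omega_0\Subset M$ be a smooth open set which is empty or carries a tame solution. Let $K\subset M$ be an embedded closed $j$-disc, $0\le j\le n-k$, with $K\cap\bar\Omega_0=\partial K$, which meets $\partial\Omega_0$ orthogonally. Then there is a smooth open set, obtained from $\Omega_0$ by attaching a handle with core $K$, which carries a tame solution.
\end{prop}

\begin{proof}
Only a neighborhood of $\bar\Omega_0\cup K$ matters, so we may assume that $M$ is closed. If $j=0$, let $\Omega_i$ be the union of $\Omega_0$ and the geodesic ball of radius $1/i$ about $K$. Then (H1) and (H2) hold, the limits in (H2) being balls and half-spaces. From now on $j\ge1$ and $m=n-j$.

\medskip\noindent{\it Step 1: The profile.}
Given $\varepsilon>0$, choose a smooth non-decreasing function $\theta(l)$ which equals $0$ for $l\le0$, equals $\pi/2$ for large $l$, and satisfies $\theta'(l)\le\varepsilon/(1+l)$ for $l\ge0$. This is possible because $\int_0^\infty(1+l)^{-1}dl=\infty$. Define a unit speed curve in the $(t,r)$-plane by $t'=\cos\theta$, $r'=\sin\theta$ and $r(0)=1$. Since $r\le1+l$ for $l\ge0$,
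\begin{equation}\label{Eq:slow}
0\le r\,\theta'\le\varepsilon .
\end{equation}
This condition is invariant under dilations and under translations in $t$. Using these, we obtain a curve $\gamma_\varepsilon$ which satisfies \eqref{Eq:slow} and consists of a horizontal ray, an arc in $[-\varepsilon,0]\times(0,\varepsilon]$, and a vertical ray in $\{t=0\}$. Let $F_\varepsilon$ be the closed region above and to the left of $\gamma_\varepsilon$. The curve is the graph of a $1$-Lipschitz function over the line $\{t=r\}$, and $F_\varepsilon$ is its epigraph.

\medskip\noindent{\it Step 2: The domains.}
Extend $K$ slightly into $\Omega_0$ to a larger closed disc $Y$, and let $r=\dist(\cdot,Y)$. Let $t$ be a smooth function on $M$ which is positive in $\Omega_0$, negative outside $\bar\Omega_0$, and equal to the signed distance near $\partial\Omega_0$. With $\varepsilon_i\to0$, put
\[
\Omega_i=\{x\in M:\ (t(x),r(x))\notin F_{\varepsilon_i}\}.
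\]
By orthogonality, $\nabla t$ is tangent to $Y$ along $\partial K$. So near a point of $\partial K$ we may use $t$ as one of the tangential Fermi coordinates about $Y$. This gives coordinates $(y,t,z)\in\RR^{j-1}\times\RR\times\RR^m$, orthonormal at that point, with $|z|=r$.

For large $i$, the set $\Omega_i$ is therefore smooth. It is the union of $\Omega_0$ with a thin tube about $K$, with the corner rounded. Hypothesis (H1) holds because $\Omega_0\subset\Omega_i\subset\Omega_0\cup\{r\le\varepsilon_i\}$ and $K$ has empty interior.

\medskip\noindent{\it Step 3: Verification of (H2).}
Let $x_i\in\Omega_i$, $\ell_i=d_i(x_i)\to0$ and $x_i\to x_\infty$. Then $x_\infty\in\partial\Omega_0\cup K$. The limit in (H2) can be computed in any smooth chart which is orthonormal at $x_\infty$.

If $x_\infty\notin K$, the limit is a half-space. If $x_\infty\in K\setminus\partial K$, then $\Omega_i$ is a round cylinder in Fermi coordinates near $x_\infty$, and the limit is a cylinder or a half-space.

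Suppose that $x_\infty\in\partial K$, and use the coordinates of Step 2. The Euclidean distance from $(y,t,z)$ to the complement of $\Omega_i$ is locally the planar distance from $(t,|z|)$ to $F_{\varepsilon_i}$. Dilate by $1/\ell_i$ and translate in $t$, so that $x_i$ corresponds to a point $(0,\tilde r_i)$. Its distance to the dilated curve $\tilde\gamma_i$ tends to $1$, and $\tilde\gamma_i$ still satisfies \eqref{Eq:slow}.

If $\tilde r_i\to\infty$, the curvature of $\tilde\gamma_i$ tends to zero within bounded distance of $(0,\tilde r_i)$. After translation these graphs subconverge to a line, and $|z|-\tilde r_i$ subconverges to a linear function. The limit is a half-space.

If $\tilde r_i$ stays bounded, the graphs $\tilde\gamma_i$ subconverge locally uniformly to a graph $\gamma\subset\{r\ge0\}$ along which $t$ and $r$ are non-decreasing. The distance functions of their epigraphs converge as well. By \eqref{Eq:slow}, the connected set $\gamma\cap\{r>0\}$ is straight. It is non-empty, since otherwise the limiting distance function would vanish on $\{r\ge0\}$. Two possibilities remain.
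\begin{itemize}
\item The curve $\gamma$ is a horizontal line. Then the limit is a cylinder $\RR^j\times B^m$.
\item The curve $\gamma$ follows the axis $\{r=0\}$ up to some point and leaves it along a ray of angle $\theta\in(0,\pi/2]$. Then the limit is a translate of $D_\theta$, or a half-space.
\end{itemize}
Thus (H2) holds, and Proposition \ref{Prop:Glue} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Exist}]
Replace $M$ by $\Omega$, and $\Omega$ by the complement of a closed collar. It then suffices to find some isotopic domain with a tame solution, as \eqref{Eq:bdry} gives the behavior at the boundary.

Take a Morse function on $\bar\Omega$ as in the definition of $h(\Omega)$, with distinct critical values. Let
\[
\emptyset=U_0\subset U_1\subset\cdots\subset U_N=\Omega
\]
be open sublevel sets at regular values which separate the critical values. Then $U_{l+1}$ is isotopic to the result of attaching to $U_l$ a handle whose core is the descending disc $K_l$. This disc has dimension at most $n-k$ and is transverse to $\partial U_l$. By the uniqueness of tubular neighborhoods and collars, the isotopy class of the result depends only on $U_l$ and $K_l$; see \cite{Ko,Mi}.

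Suppose inductively that an isotopy carries $U_l$ onto a set $\Omega_0$ which is empty or has a tame solution. Move $K_l$ by the same isotopy. A further isotopy preserving $\Omega_0$ makes the disc orthogonal to $\partial\Omega_0$. Proposition \ref{Prop:Handle} now gives a set isotopic to $U_{l+1}$ with a tame solution. The theorem follows after $N$ steps.
\end{proof}

\subsection{Three lemmas}\label{ssec:lemmas}

For the rest of the paper we work in $\RR^n$. The first lemma is proved in the appendix.

\begin{lem}\label{Lem:Grad}
If a locally Lipschitz viscosity solution $w$ of \eqref{Eq} is differentiable at $x_0$, then $\|\nabla w-\nabla w(x_0)\|_{L^\infty(B_r(x_0))}\to0$ as $r\to0$.
\end{lem}

For a symmetric matrix $X$, let $\Lambda_j(X)$ be the sum of its $j$ smallest eigenvalues. This is the minimum of the trace $\tr_PX$ over all $j$-planes $P$, so $\Lambda_j$ is superadditive. If $\Lambda_j(X)>0$, then $X$ has at most $j-1$ negative eigenvalues. If $j\ge n-k+1$, then $\Lambda_j\ge0$ on $\bar\Gamma_k$. We write $w_\varepsilon$ for the standard mollification of $w$ at scale $\varepsilon$.

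\begin{lem}\label{Lem:Moll}
Let $n-k+1\le j\le n$. Let $w$ be a viscosity solution of \eqref{Eq} in $B_{2\varepsilon}(x)$ which is $L$-Lipschitz and satisfies $w\ge a>0$. Then
\[
\Lambda_j\big(-\nabla^2w_\varepsilon(x)\big)\ge-\frac{jL^2}{2a}.
\]
\end{lem}

\begin{proof}
A test function $\varphi$ touching $w$ from below has $|\nabla\varphi|\le L$ at the contact point. So $-\nabla^2\varphi+\frac{L^2}{2a}I\in\Gamma_k$ there, by Definition \ref{Def:visc}(a). Hence, for every $j$-plane $P$ and every $\tau>0$, the function $v=-w+\frac{L^2}{4a}|\cdot|^2$ satisfies
\[
\tr_P\nabla^2v+\tau\Delta v\ge0
\]
in the viscosity sense. After a linear change of variables this says that $v$ is subharmonic, so the inequality passes to $v_\varepsilon$. Now let $\tau\to0$.
\end{proof}

The potential in the next lemma is a sum of smoothed Riesz kernels. Such kernels are a standard tool for removing singularities of subsolutions; see Harvey and Lawson \cite{HL}.

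\begin{lem}\label{Lem:Pot}
Let $1\le j\le n$, and let $Z\subset\RR^n$ be compact with $\HH^j(Z)=0$. Given $\delta,N>0$, there are $\phi\in C^\infty(\RR^n)$ and an open set $U\supset Z$ such that
\[
\phi(0)=0,\qquad|\nabla\phi|\le\delta\ \text{ and }\ \Lambda_j(\nabla^2\phi)\ge0\ \text{ in }\RR^n,\qquad\Lambda_j(\nabla^2\phi)\ge N\ \text{ in }U.
\]
\end{lem}

\begin{proof}
Let $\tau\in(0,1)$. Cover $Z$ by finitely many closed dyadic cubes $Q_a$, with centers $x_a$ and sides $r_a$, such that $\sum r_a^j\le\tau$. If some dyadic cube $Q$ of side $\ell$ satisfies $\sum_{Q_a\subset Q}r_a^j>\ell^j$, replace the cubes it contains by $Q$. This lowers both the sum and the number of cubes, so after finitely many replacements there is no such $Q$. Then, for all $x\in\RR^n$ and $t>0$,
\begin{equation}\label{Eq:pack}
\sum_{\{a\,:\,r_a+|x-x_a|\le t\}}r_a^j\le\min(Ct^j,\tau).
\end{equation}

Let $p(x)=\int_0^{|x|}s(1+s^2)^{-j/2}\,ds$, which is smooth. Its Hessian has the eigenvalue $q=(1+|x|^2)^{-j/2}$ in the $n-1$ tangential directions, and the eigenvalue $q\big(1-\frac{j|x|^2}{1+|x|^2}\big)$ in the radial direction. Therefore
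\[
\Lambda_j(\nabla^2p)=j(1+|x|^2)^{-\frac j2-1}>0,\qquad|\nabla p|\le C(1+|x|)^{1-j}.
\]
Put $U=\bigcup_aB_{\sqrt n\,r_a}(x_a)$, and let $\phi$ be equal, up to an additive constant, to
\[
N(1+n)^{\frac j2+1}\sum_ar_a^2\,p\Big(\frac{x-x_a}{r_a}\Big).
\]
The two inequalities for $\Lambda_j(\nabla^2\phi)$ follow from superadditivity. Moreover,
\[
|\nabla\phi(x)|\le CN\sum_ar_a^j\,(r_a+|x-x_a|)^{1-j}.
\]
For $j=1$ this is at most $CN\tau$. For $j\ge2$, we group the terms according to the dyadic size $t$ of $r_a+|x-x_a|$ and use \eqref{Eq:pack}. This gives the bound
\[
CN\sum_{t\in2^{\mathbb Z}}\min(t,\tau t^{1-j})\le CN\tau^{1/j}.
\]
It remains to choose $\tau$ small.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Size}}\label{ssec:size}

Let $w=w_\Omega$. By \eqref{Eq:LNX}, for every small $a>0$ the function $w$ is smooth with $|\nabla w|\ge\frac12$ on $\{0<w<4a\}$, and $\{w\ge a\}$ is diffeomorphic to $\bar\Omega$. Fix such an $a$.

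\begin{prop}\label{Prop:Morse}
Let $n-k+1\le j\le n-1$ and suppose that $\HH^j(J(\Omega))=0$. For every $\eta\in(0,a)$ there is a Morse function $\rho$ on $\Omega$ such that $|\rho-w|<\eta$, $\rho=w$ on $\{w\le2a\}$, and every critical point of $-\rho$ has index at most $j-1$.
\end{prop}

\begin{proof}
Let $W=\{w\ge3a\}$, and fix $\zeta\in C_c^\infty(\{w>2a\})$ with $0\le\zeta\le1$ and $\zeta=1$ near $W$. Let $L=\|\nabla w\|_{L^\infty(\{w>a\})}$ and $C_1=1+\sup_\Omega|x|$. We will choose a small $\delta>0$ and then a small $\varepsilon>0$. Our first requirement is
\begin{equation}\label{Eq:delta}
(C_1+1)^2\delta<2a .
\end{equation}
Let
\[
Z=\Big\{x\in W:\ \lim_{r\to0}\operatorname*{ess\,osc}_{B_r(x)}\nabla w\ge\delta\Big\}.
\]
This set is compact, and $Z\subset J(\Omega)$ by Lemma \ref{Lem:Grad}. Let $\phi$ and $U$ be given by Lemma \ref{Lem:Pot} with $N=jL^2/(2a)$. Since $W\setminus U$ is compact and disjoint from $Z$, for small $\varepsilon$ we have
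\begin{equation}\label{Eq:osc}
\operatorname*{ess\,osc}_{B_{2\varepsilon}(x)}\nabla w<\delta\qquad\text{for all }x\in W\setminus U .
\end{equation}
We also take $\varepsilon$ so small that $w>a$ on $B_{2\varepsilon}(x)$ for all $x\in W$. Define
\[
\rho=w+\zeta\Big(w_\varepsilon-w-\frac\delta2|x|^2-\phi\Big).
\]
This function is smooth, because $w$ is smooth outside $W$. If $\delta$ and then $\varepsilon$ are small, then $|\rho-w|<\eta$ and $|\nabla\rho|\ge\frac14$ outside $W$. Near $W$,
\[
-\nabla^2\rho=-\nabla^2w_\varepsilon+\delta I+\nabla^2\phi .
\]

Let $x\in W$ be a critical point of $\rho$. If $x\in U$, Lemma \ref{Lem:Moll} gives
\[
\Lambda_j(-\nabla^2\rho(x))\ge-\frac{jL^2}{2a}+j\delta+N>0 .
\]
If $x\notin U$, we use that $|\nabla w_\varepsilon(x)|=|\delta x+\nabla\phi(x)|\le C_1\delta$. The vector $\nabla w_\varepsilon(x)$ is an average of $\nabla w$ over $B_\varepsilon(x)$. So \eqref{Eq:osc} gives $|\nabla w|\le(C_1+1)\delta$ almost everywhere in $B_{2\varepsilon}(x)$. By Lemma \ref{Lem:Moll} and \eqref{Eq:delta},
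\[
\Lambda_j(-\nabla^2\rho(x))\ge-\frac{j(C_1+1)^2\delta^2}{2a}+j\delta>0 .
\]

Thus $\Lambda_j(-\nabla^2\rho)>0$ on the critical set of $\rho$, which is compact. This property survives $C^2$-small perturbations supported in $\{w>2a\}$, and one such perturbation makes $\rho$ a Morse function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Size}]
Suppose that $\HH^h(J(\Omega))=0$, and apply Proposition \ref{Prop:Morse} with $j=h$. We have $\{\rho\ge a\}=\{w\ge a\}$, and $a$ is a regular value of $\rho$. So $-\rho$ gives a handle decomposition of a manifold diffeomorphic to $\bar\Omega$ with all indices at most $h-1$. This contradicts the definition of $h$.
\end{proof}

\subsection{Proofs of Theorem \ref{Thm:Main}, Corollary \ref{Cor:Dich} and Proposition \ref{Prop:Neck}}\label{ssec:rest}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
A smooth solution of \eqref{Eq}-\eqref{BC} is a viscosity solution, and viscosity solutions are unique. So (iii) implies (i) by Theorem \ref{Thm:Exist}. Clearly (i) implies (ii). If (iii) fails, then every isotopic $\Omega'$ has $h(\Omega')=h(\Omega)\ge n-k+1$. Theorem \ref{Thm:Size} then gives $\HH^{n-k+1}(J(\Omega'))>0$, so (ii) fails.
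\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Dich}]
If $\partial\Omega$ is disconnected, then $H_{n-1}(\Omega;\mathbb Z)\ne0$ by Alexander duality, and so $h(\Omega)=n-1$. In view of Theorems \ref{Thm:Main} and \ref{Thm:Size}, it remains to show that $J(\Omega)$ always has $\sigma$-finite $\HH^{n-1}$-measure.

Let $w=w_\Omega$. On a compact subset of $\Omega$, Lemma \ref{Lem:Moll} with $j=n-1$ shows that $X=-\nabla^2w_\varepsilon+CI$ satisfies $\Lambda_{n-1}(X)\ge0$, with $C$ independent of $\varepsilon$. This means that the largest eigenvalue of $X$ is at most $\tr X$, and hence $|X|\le C(n)\tr X$. Integrating against a cutoff function, we find that $\nabla^2w_\varepsilon$ is bounded in $L^1_{\rm loc}$. So $\nabla w\in BV_{\rm loc}(\Omega)$.

By the Federer-Vol'pert theorem \cite[Theorem 3.78]{AFP}, the set where $\nabla w$ has no approximate limit is countably $\HH^{n-1}$-rectifiable. This set contains $J(\Omega)$, because a Lipschitz function is differentiable at every Lebesgue point of its gradient.
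\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Neck}]
Write $x=(x',x_n)$, and let $Q=\{x_n=0,\ |x'|\le20\}$ and $\Sigma=\partial Q$. Consider a smooth bounded domain $\Omega$ with the following two properties.
\begin{itemize}
\item $\Omega$ contains $Q$ and the $10$-neighborhood of $\Sigma$.
\item $\bar\Omega$ is disjoint from $\bar B_1(2e_n)$ and from $\{x'=0,\ |x_n|\ge1\}$.
\end{itemize}
There is a smooth ball with these properties, namely a thickening of $Q$ which is thin at the center and thick near the rim. Taking its boundary connected sum with a distant copy of a given domain, we obtain such an $\Omega$ in every isotopy class.

By Lemma \ref{Lem:Balls}, $w_\Omega\ge5$ on $\Sigma$, and $w_\Omega\le4$ on the part of the $x_n$-axis in $\Omega$. Suppose that $\HH^{n-1}(J(\Omega))=0$. Choose $a<\frac14$ with $w_\Omega>2a$ on $Q$, and let $\rho$ be given by Proposition \ref{Prop:Morse} with $j=n-1$. Let $b\in(\frac{17}4,\frac{19}4)$ be a regular value of $\rho$.

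The set $\{\rho\ge a\}$ is obtained from $\{\rho\ge b\}$ by attaching handles of index at most $n-2$. Hence the map
\[
H_{n-2}(\{\rho\ge b\})\to H_{n-2}(\{\rho\ge a\})
\]
is injective. The sphere $\Sigma$ lies in $\{\rho\ge b\}$. It is not null-homologous there, since it links the $x_n$-axis and $\{\rho\ge b\}$ misses that axis. But it bounds $Q$ in $\{\rho\ge a\}$, a contradiction.
\end{proof}

\appendix
\section{Appendix: Proof of Lemma \ref{Lem:Grad}}

We prove a viscosity version of the interior gradient estimate for Hessian equations \cite{Tr,CW}, using the method of Ishii and Lions \cite{IL}. For a symmetric matrix $X$ let
\[
G(X)=\sup\{t:\ X-tI\in\Gamma_k\}.
\]
The function $G$ is concave, non-decreasing, positively homogeneous and invariant under orthogonal conjugation. It satisfies $G(X+tI)=G(X)+t$, and $G(X)\ge0$ if and only if $X\in\bar\Gamma_k$.

\medskip\noindent{\it Step 1:} We show that there is $c=c(n,k)>0$ with the following property. If $X\in\bar\Gamma_k$, $|e|=1$, $\mu>0$ and $X(e,e)\le-2\mu$, then
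\begin{equation}\label{Eq:gain}
G(X+\mu\,e\otimes e)\ge c\mu .
\end{equation}

Let $X'=X+\mu\,e\otimes e$ and $T=X'-G(X')I\in\bar\Gamma_k$. Choose an orthonormal basis in which $T$ is diagonal, with entries $\lambda_1\ge\cdots\ge\lambda_n$, and let $e_1,\ldots,e_n$ be the components of $e$ in this basis. Since $G(X')\ge0$, we have $T(e,e)<0$, so $\lambda_n<0$ and $k<n$. From $\lambda_k+\cdots+\lambda_n\ge0$ we get $-\lambda_n\le(n-k)\lambda_k$. With $\omega=\sum_{i\ge k}e_i^2$,
\[
0>T(e,e)\ge(1-\omega)\lambda_k+\omega\lambda_n\ge\big(1-(n-k+1)\omega\big)\lambda_k .
\]
Hence $\omega\ge1/n$.

By concavity and homogeneity, there is $F\in\RR^n$ such that $G(Y)\le\sum F_iY_{ii}$ for all diagonal $Y$, with equality at $Y=X'$. The properties of $G$ give $F_i\ge0$ and $\sum F_i=1$. By symmetry we may rearrange $F$ so that $F_1\le\cdots\le F_n$.

For a small $\tau=\tau(n,k)>0$, the vector with first $k$ entries $1$ and remaining entries $-\tau$ lies in $\Gamma_k$. Testing with it gives $\sum_{i\le k}F_i\ge\tau\sum_{i>k}F_i$, and so $F_k\ge\frac{\tau}{k(1+\tau)}$.

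Finally, the diagonal part of $X$ is an average of orthogonal conjugates of $X$. Therefore
\[
0\le G(X)\le\sum_iF_iX_{ii}=G(X')-\mu\sum_iF_ie_i^2\le G(X')-\mu F_k/n ,
\]
which proves \eqref{Eq:gain}.

\medskip\noindent{\it Step 2:} Let $v\in C(\bar B_1)$ satisfy $|v|\le1$. Suppose that $G(\nabla^2\varphi)\ge-1$ wherever a test function $\varphi$ touches $v$ from above, and that $G(\nabla^2\varphi)\le1$ wherever it touches from below. We show that $v$ is $K$-Lipschitz in $B_{1/2}$, with $K=K(n,k)$.

Fix $\bar x\in B_{1/2}$, let $\Theta(t)=t-t^2/8$, and consider
\[
v(x)-v(y)-K\Theta(|x-y|)-32|x-\bar x|^2\qquad\text{on }\bar B_1\times\bar B_1 .
\]
Suppose that the maximum is positive. For large $K$, a maximum point satisfies $|x-\bar x|<\frac14$ and $0<|x-y|<\frac14$, so it is interior. Let $e=(x-y)/|x-y|$, and let $H$ be the Hessian of $K\Theta(|\cdot|)$ at $x-y$. Then $H(e,e)=-K/4$.

The theorem on sums \cite[Theorem 3.2]{CIL} gives symmetric matrices $X$ and $Y$ with $G(X)\ge-1$, $G(Y)\le1$ and
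\[
X(\xi,\xi)-Y(\xi',\xi')\le H(\xi-\xi',\xi-\xi')+65|\xi|^2+|\xi'|^2\qquad\text{for all }\xi,\xi'\in\RR^n.
\]
First take $\xi=e$ and $\xi'=0$. Then take $\xi'=O\xi$, where $O=I-2e\otimes e$. We obtain
\[
X(e,e)\le-\frac K4+65,\qquad OYO\ge X+Ke\otimes e-66I .
\]
For large $K$, we may apply \eqref{Eq:gain} to $X+I\in\bar\Gamma_k$ with $\mu=K/16$. This yields
\[
1\ge G(Y)=G(OYO)\ge\frac{cK}{16}-67,
\]
which is false for large $K$. So the maximum is not positive. Taking $x=\bar x$, we get $v(\bar x)-v(y)\le K|\bar x-y|$ for all $y\in B_1$.

\medskip\noindent{\it Step 3:} We prove the lemma. Near $x_0$, the function $w$ is Lipschitz and bounded below. By Definition \ref{Def:visc}(a), a test function touching $w$ from below satisfies $G(-\nabla^2\varphi)\ge-C$. By (b), one touching from above satisfies $G(S[\varphi])\le\frac12$, because $G(S[\varphi])>\frac12$ would give $S[\varphi]\in\Gamma_k$ and $f(S[\varphi])>\frac12$. So in this case $G(-\nabla^2\varphi)\le C$.

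Put
\[
v_r(x)=-\frac{w(x_0+rx)-w(x_0)-r\,\nabla w(x_0)\cdot x}{r},\qquad\varepsilon_r=Cr+\sup_{B_1}|v_r| .
\]
Differentiability at $x_0$ gives $\varepsilon_r\to0$, and Step 2 applies to $v_r/\varepsilon_r$. Hence $|\nabla w-\nabla w(x_0)|\le K\varepsilon_r$ almost everywhere in $B_{r/2}(x_0)$.\hfill$\Box$

\end{document}
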